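# A small ultrafilter on ω₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is consistent, relative to ZFC, that a uniform ultrafilter on $\omega_1$ is generated by fewer than $2^{\aleph_1}$ sets. This solves a problem of Kunen. In the same model the cofinality of ${}^{\omega_1}\omega$ is less than $2^{\aleph_1}$, which solves a problem of Jech and Prikry. The continuum in our model is $\aleph_3$, and an argument with Kurepa trees shows that no smaller value is possible in Kunen's problem.

## 1. Introduction

An ultrafilter $U$ satisfies $\mathrm{Gal}(U,\mu,\nu)$ if among any $\nu$ members of $U$ there are $\mu$ whose intersection is in $U$. Benhamou, Garti and Shelah [BGS] used Kurepa trees to make this Galvin property fail at a measurable cardinal. At the opposite extreme, if $\nu$ is regular and $U$ has a base of size less than $\nu$, then $\mathrm{Gal}(U,\nu,\nu)$ holds.

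Let $\mathfrak u(\kappa)$ be the least size of a base of a uniform ultrafilter on $\kappa$, so that $\kappa^+\le\mathfrak u(\kappa)\le2^\kappa$. In the 1970s Kunen asked whether $\mathfrak u(\omega_1)<2^{\aleph_1}$ is consistent. This is a motivating problem in the study of the Galvin property and of Tukey types of ultrafilters; see [BMS].

The inequality $\mathfrak u(\kappa)<2^\kappa$ has been obtained from large cardinals for the following uncountable $\kappa$:

- supercompact $\kappa$ (Carlson, unpublished; see [BMS]);
- singular $\kappa$, including $\aleph_\omega$ (Garti, Gitik and Shelah [GGS]);
- $\aleph_{\omega+1}$, and a weakly inaccessible continuum (Raghavan and Shelah [RS]);
- $\aleph_n$ for $3\le n<\omega$ (Eshkol [Es], from a huge cardinal, using ideals of Eskew and Hayut).

At $\omega_1$, Benhamou, Moore and Serafin [BMS] used a construction of Laver to obtain, from large cardinals, a uniform ultrafilter that is not of maximal Tukey type. Kunen's problem itself remained open. So did the problem of Jech and Prikry [JP], whether the cofinality of ${}^{\omega_1}\omega$ can be less than $2^{\aleph_1}$. The latter was open with any uncountable cardinal in place of $\omega_1$; see [Br].

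**Theorem A.** *Assume GCH. There is a cardinal-preserving forcing extension in which $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$ and:*

1. *some uniform ultrafilter $U$ on $\omega_1$ is generated by $\aleph_2$ sets;*
2. *there are $\aleph_2$ functions in ${}^{\omega_1}\omega$ such that every function in ${}^{\omega_1}\omega$ is everywhere dominated by one of them;*
3. *there are $\aleph_2$ uncountable subsets of $\omega_1$ such that every uncountable subset of $\omega_1$ contains one of them.*

These statements answer Problems 8.5 (Kunen), 8.1 (Jech–Prikry) and 8.4 (Kunen) of Miller's list [Mi]. By the pigeonhole principle, the model satisfies $\mathrm{Gal}(U,2^{\aleph_1},2^{\aleph_1})$ and $\binom{\omega_3}{\omega_1}\to\binom{\omega_3}{\omega_1}_\omega$.

**Theorem B (ZFC).** *A downward closed subtree of $2^{<\omega_1}$ of size $\aleph_1$ has at most $\mathfrak u(\omega_1)$ cofinal branches. Consequently, $2^{\aleph_0}\le\aleph_2$ implies $\mathfrak u(\omega_1)=2^{\aleph_1}$.*

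**The method.** We add a point $x\in2^{\omega_3}$ by imposing systems of $\aleph_1$ Boolean equations on it. Each system lives in an extension by a proper forcing of size $\aleph_1$, and that forcing is itself part of the condition. Only $\aleph_2$ of these small extensions occur. Every new function on $\omega_1$ is read continuously from $x$ over one of them. The main work is to take limits of length $\omega_1$ while keeping the small forcing proper (Section 4).

The construction draws on Silver–Grigorieff forcing, Jensen's method of building perfect-set forcings from generic conditions, Koszmider's chains modulo finite [Ko], and Todorcevic's side conditions. Section 5 is an analogue of Laver's theorem on products of Sacks forcing [La]. It uses idempotent ultrafilters in the manner of Galvin and Glazer.

**Conventions.** Stronger conditions are smaller. In Sections 3–6 the ground model $V$ satisfies GCH. A *model* is a countable $M\prec(H(\theta),\in,<_\theta)$, where $\theta$ is a fixed large regular cardinal and $<_\theta$ is a well-order. Its *height* is $\delta_M=M\cap\omega_1$.

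Several definitions require a property of $M\cap H(\omega_4)$ for all models $M$ containing a given object. It suffices to verify such a property for models containing an additional parameter: it then holds on a club, and by elementarity such a club belongs to every model containing the given object.

We use the following standard fact.

**(G)** If $q$ is $(M,Q)$-generic and is compatible with a member of a set $I\in M$ of conditions, then $q$ is compatible with a member of $I\cap M$.

## 2. A Ramsey lemma

We use the dense-set form of the Halpern–Läuchli theorem ([HL]; see [To, Chapter 3]):

> For every finite coloring of $(2^{<\omega})^d$, $d<\omega$, there are a color and nodes $t_j$ ($j<d$) with the following property. For every $n$ there are sets $A_j\subseteq2^{<\omega}$ whose product has that color, such that each node of length $n$ extending $t_j$ has an extension in $A_j$.

Let $X$ be countable, and let $\Omega$ be the set of finitely supported functions $X\to2$. In this section $\mathcal P$ ranges over finite partitions of $X$, $S$ over finite subsets of $X$, and $T$ over finite subsets of $\Omega$.

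Let $\Phi(\mathcal P,S)$ consist of the maps $\varphi:\Omega\to\Omega$ such that $\varphi(y)\restriction S=y\restriction S$ and, for each $P\in\mathcal P$, the function $\varphi(y)\restriction P$ depends only on $y\restriction P$. This set is closed under composition. It shrinks when $\mathcal P$ is refined or $S$ is enlarged.

Let $\chi$ be a finite coloring of $\Omega$. Call $T$ *$(\chi,\mathcal P)$-stable* if there is $S_0$ such that for all $T'$ and $S'$ there is $\psi\in\Phi(\mathcal P,S')$ with
$$\chi(\psi(y'))=\chi(y)\quad\text{whenever $y\in T$ and $y'\in T'$ agree on }S_0 .$$

**Lemma 2.1.** *For every $\chi_0:\Omega\to2$ there is $\chi:\Omega\to2$ with the following property. For all $T,\mathcal P,S$ there is $\varphi\in\Phi(\mathcal P,S)$ such that $\varphi[T]$ is $(\chi,\mathcal P)$-stable and*
$$\chi_0(\varphi(y))=\chi(\varphi(y))=\chi(y)\qquad(y\in T).$$

*Proof.* We first show that for any finite coloring $\chi$ and any $T,\mathcal P,S$, some $\varphi\in\Phi(\mathcal P,S)$ makes $\varphi[T]$ stable. We may assume that $S$ contains the supports of the members of $T$.

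Take a coordinate $j=(P,z)$ for each $P\in\mathcal P$ and $z\in\{y\restriction P:y\in T\}$, and enumerate each $P\setminus S$. At coordinate $j$, a node of $2^{<\omega}$ codes the function on $P$ that agrees with $z$ on $S$, follows the node along the enumeration, and is zero afterwards. Surplus digits are ignored if $P$ is finite. Given a tuple of nodes and $y\in T$, let $\hat y$ be the union of the functions coded at the coordinates $(P,y\restriction P)$. Color the tuple by $\langle\chi(\hat y):y\in T\rangle$.

Apply Halpern–Läuchli, and fix a tuple of the resulting color extending the nodes $t_j$. On each $P$, let $\varphi$ send $z$ to the function coded at $(P,z)$ and fix all other functions. Let $S_0$ contain $S$ and all positions covered by the $t_j$.

Given $T'$ and $S'$, take $n$ at least the length of every $t_j$, and so large that $S$ and the first $n$ positions of the sets $P\setminus S$ cover $S'$. Take the corresponding $A_j$. If a function on $P$ agrees with $z$ on $S$ and its digits extend $t_{(P,z)}$, send it to a function coded in $A_{(P,z)}$ with the same first $n$ digits. Fix all other functions. This defines $\psi$ and proves stability.

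Stability passes to subsets, to coarser partitions, and from a tuple of colorings to each of them. Hence the sets
$$\Phi(\mathcal P,S)\qquad\text{and}\qquad\{\varphi:\varphi[T]\text{ is }(\chi,\mathcal P)\text{-stable}\},$$
for all values of the parameters, have the finite intersection property. The ultrafilters on $\Omega^\Omega$ containing all these sets form a nonempty compact right-topological semigroup under
$$A\in\mathcal U\cdot\mathcal V\iff\{\varphi:\{\psi:\psi\circ\varphi\in A\}\in\mathcal V\}\in\mathcal U .$$
By the Ellis–Numakura lemma, it contains an idempotent $\mathcal U$. Put $\chi(y)=\lim_{\varphi\to\mathcal U}\chi_0(\varphi(y))$. Idempotence gives $\lim_{\varphi\to\mathcal U}\chi(\varphi(y))=\chi(y)$. So for given $T,\mathcal P,S$, $\mathcal U$-almost every $\varphi$ is as required. ∎

## 3. States

### Systems of equations

Put $\lambda=\omega_3$. Its elements are *bits*, and a *block* is an interval $[\omega\nu,\omega\nu+\omega)$.

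An *equation* is an expression $x(\xi)=u(x\restriction a)$, where $a$ is a finite subset of $\xi$ and $u:2^a\to2$. Its *head* is $\xi$ and its *arguments* are the elements of $a$. It is *constant* if $a=\emptyset$. We identify a finite partial function $\lambda\to2$ with a set of constant equations.

A *system* is a set $p$ of equations with distinct heads. We write $\mathrm{hd}(p)$ for the set of heads, and call all other bits *free*. We write $p\restriction f$ for the set of equations with heads in $f$, and $K(p)\subseteq2^\lambda$ for the set of solutions. A system is *in* $N$ if all its heads and arguments belong to $N$.

Every assignment of the free bits extends uniquely to a solution, and each bit then depends on finitely many free bits. It follows that $K(r')\subseteq K(r)$ implies $\mathrm{hd}(r)\subseteq\mathrm{hd}(r')$, and that $K(r')=K(r)$ if in addition the heads are the same. By compactness, inclusion of solution sets is absolute. Put
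$$r\vee r'=r\cup\big(r'\restriction(\lambda\setminus\mathrm{hd}(r))\big).$$
If $K(r')\subseteq K(r)$, then $K(r\vee r')=K(r')$.

A *modification in $N$* consists of a finite $f\subseteq N$ and a system $v$ in $N$ with heads in $f$. It acts on $p$ by replacing $p\restriction f$ with $v$. If $\dot p$ names a system in $N$, a *variant* of $\dot p$ is the name obtained by applying a specified modification in $N$. A system in $N$ that is forced to differ finitely from $\dot p$ equals a variant below some stronger condition. We use this without comment.

### Frames

All sets of pairs $(\xi,\gamma)$ of bits are tacitly restricted to $\gamma<\xi$. Put $Z\restriction N=Z\cap(N\times\lambda)$ and $\partial N=N\times(\lambda\setminus N)$. A pair $(\xi,\gamma)$ should be read as "an equation with head $\xi$ is not to use $\gamma$".

A *frame* is a pair $(N,\mathcal Z)$ satisfying (Z0)–(Z3) below, where $N$ is a union of at most $\aleph_1$ blocks and $\mathcal Z$ is a possibly improper ideal on $N\times\lambda$ with at most $\aleph_1$ generators.

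- **(Z0)** $\partial N\in\mathcal Z$, and $\{\xi\}\times\lambda\in\mathcal Z$ for $\xi\in N$. For every $Z\in\mathcal Z$ and every block $b$, the set $Z\cap(b\times b)$ is finite.

The next three clauses are required for every model $M$ containing the frame.

- **(Z1)** The set $Z_M=\partial(N\cap M)\cup\bigcup_{Z\in\mathcal Z\cap M}Z\restriction(N\setminus M)$ belongs to $\mathcal Z$.
- **(Z2)** For every $Z\in\mathcal Z$ there is $Z^*\in\mathcal Z\cap M$ with $Z\cap M\subseteq Z^*$.
- **(Z3)** For every $\xi\in N\setminus M$ there is $B\in M$ with $\xi\in B\subseteq N$, such that $(\xi,\gamma)\notin Z$ for all $\gamma\in B\cap M$ and $Z\in\mathcal Z\cap M$.

A frame $(N',\mathcal Z')$ *extends* $(N,\mathcal Z)$ if $N\subseteq N'$ and $\mathcal Z=\{Z\restriction N:Z\in\mathcal Z'\}$.

A *promise* is a pair $Y=(Z,F)$ with $Z\in\mathcal Z$ and $F\in[N]^{<\omega}$. It *forbids* an equation with head $\xi$ if $\xi\in F$, or if $(\xi,\gamma)\in Z$ for some argument $\gamma$. Let $[Y]$ be the set of forbidden equations, and let $[Z]=[(Z,\emptyset)]$. Unions and inclusions of promises are taken coordinatewise.

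A *direction* is a decreasing sequence $\langle B_n:n<\omega\rangle$ of subsets of $N$ such that for every $\gamma\in B_0$ and $Z\in\mathcal Z$ there is $n$ with $\gamma<\xi$ and $(\xi,\gamma)\notin Z$ for all $\xi\in B_n$. A *fan* is a termwise union of finitely many directions. Promises and fans of a frame remain so in every extension.

### States and their order

A *state* is a tuple $s=(N,\mathcal Z,Q,\dot p,\dot C,\dot{\mathcal F})$ with these properties.

- **(S1)** $(N,\mathcal Z)$ is a frame. $Q$ is a Boolean algebra of size at most $\aleph_1$ whose universe is a subset of $\omega_2$. Conditions of $Q$ are its nonzero elements.
- **(S2)** $Q$ forces that $\dot p$ is a system in $N$, that every block has infinitely many free bits, and that $\dot p\cap[Z]$ is countable for each $Z\in\mathcal Z$.
- **(S3)** $\dot C$ names a subset of $\omega_1$. For every model $M\ni s$, each condition forcing $\delta_M\in\dot C$ is $(M,Q)$-generic, and each condition in $M$ has an extension forcing $\delta_M\in\dot C$.
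- **(S4)** $\dot{\mathcal F}$ names a family of $\aleph_1$ uncountable subsets of $\omega_1$ that contains all tails and is closed under finite intersections.

In particular, $Q$ is proper. We use nice names, coding $\mathcal F$ by a subset of $\omega_1\times\omega_1$. So there are only $\aleph_2$ possibilities for $(Q,\dot C,\dot{\mathcal F})$. There is a trivial state with $N=\emptyset$. We often omit dots.

If $\delta_M\in C$, then $M[H]\cap V=M$ for the generic filter $H$. Together with (S2), this gives:

**(3.1)** If $M$ contains $s$ and a variant $r$ of $p$, and $\delta_M\in C$, then $r\cap[Z_M]=\emptyset$. In particular, every equation of $r$ with head in $M$ belongs to $M$.

Suppose that $Q$ is a regular subalgebra of $Q'$. Say that $q\in Q$ *lifts to* $(q',\Psi)$ if for every condition $q_0\le q$ in $Q$, some condition below $q_0\wedge q'$ in $Q'$ forces $\Psi$.

Define $s'\le s$ if the frame of $s'$ extends that of $s$, $Q$ is a regular subalgebra of $Q'$, and the following hold.

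- **(O1)** $Q'$ forces that $p\setminus p'$ is finite, that $(p'\setminus p)\cap[Z]$ is finite for each $Z\in\mathcal Z$, and that $\mathcal F\subseteq\mathcal F'$.

- **(O2)** For every condition $q'\in Q'$ there are a condition $q\in Q$, a countable $E\subseteq\lambda$ and a club $\Gamma\subseteq\omega_1$ such that, for every promise $Y$ of $s$ and every finite $\sigma\subseteq\Gamma$, the condition $q$ lifts to
$$\big(q',\ \ \sigma\cap C\subseteq C'\text{ and }\mathrm{hd}((p'\setminus p)\cap[Y])\subseteq E\big).$$
If $q'=1$, one can take $q=1$.

- **(O3)** For every condition $q'\in Q'$ and every fan $\langle B_n\rangle$ of $s$ there are a condition $q\in Q$, an integer $n$ and a finite set $w$ of equations such that, for every promise $Y=(Z,F)$ of $s$ with $F\subseteq B_n$, the condition $q$ lifts to
$$\big(q',\ \ (p'\setminus p)\cap[Y]\subseteq w\big).$$

We call a condition $q$ as in (O2) a *reduction* of $q'$. If $q'\le q_0\in Q$, then every reduction of $q'$ is below $q_0$.

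The relation $\le$ is reflexive. It is also transitive. Given $s''\le s'\le s$, apply (O2) or (O3) to the upper pair, and then apply it to the resulting condition for the lower pair. Since $p''\setminus p\subseteq(p''\setminus p')\cup(p'\setminus p)$, it suffices to take unions of the sets $E$ and $w$, intersect the clubs, and take the larger integer.

**Lemma 3.2.** *Suppose that $s$ and $s'$ have the same $(Q,\dot C,\dot{\mathcal F})$, and that $R=N\cap N'$ is an initial segment of both $N$ and $N'$. Suppose that $\mathcal Z$ and $\mathcal Z'$ have the same restrictions to $R$, and that $p\restriction R=p'\restriction R$ is forced. Then*
$$\big(N\cup N',\ \{Z\cup Z':Z\in\mathcal Z,\,Z'\in\mathcal Z'\},\ Q,\ p\cup p',\ C,\ \mathcal F\big)$$
*is a state extending both.*

*Proof.* The new ideal restricts to $\mathcal Z$ on $N$ and to $\mathcal Z'$ on $N'$. For a model containing both states, each frame axiom is checked separately on $N$ and $N'$. The same holds for (S2). The equations of $p'\setminus p$ have heads outside $N$, so no promise of $s$ forbids them. Thus (O1)–(O3) are immediate, and symmetrically for $s'$. ∎

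In particular, any block $b$ can be added to a state. Use the frame on $b$ generated by $\partial b$ and the finite sets, with the empty system.

## 4. Limits

Let $\delta\le\omega_1$ be a limit ordinal, and let $\langle s_k:k<\delta\rangle$ be a decreasing sequence of states. We define a lower bound $s_\delta$, called its *limit*. When $\delta=\omega_1$ we assume that the sequence is *continuous*: $s_\beta$ is the limit of $\langle s_k:k<\beta\rangle$ for every countable limit $\beta$. The case $\delta=\omega_1$ relies on the results for countable $\delta$.

A model *contains the construction* if it contains the sequence and all the objects defined from it below.

### The frame

Put $N_\delta=\bigcup_{k<\delta}N_k$. For countable $\delta$, call a model $M$ *$\delta$-suitable* if $\delta\subseteq M$ and $s_k\in M$ for every $k<\delta$. Let $\Gamma_\delta$ be the set of heights of such models. For a $\delta$-suitable $M$ of height $\beta$, put
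$$N_\delta^\beta=N_\delta\cap M,\qquad Z_\delta^\beta=\partial N_\delta^\beta\cup\bigcup_{k<\delta}\ \bigcup_{Z\in\mathcal Z_k\cap M}Z\restriction(N_\delta\setminus M).$$
These sets, and the sets $Q_k\cap M$, depend only on $\beta$. Indeed, $M$ contains the $<_\theta$-least enumerations by $\omega_1$ of $N_k$, of $Q_k$, and of a cofinal subfamily of $\mathcal Z_k$.

Let $\mathcal Z_\delta$ be generated by $\bigcup_k\mathcal Z_k$, by $\partial N_\delta$ and, if $\delta$ is countable, by the sets $Z_\delta^\beta$ for $\beta\in\Gamma_\delta$.

**Lemma 4.1.** *$(N_\delta,\mathcal Z_\delta)$ is a frame extending each $(N_k,\mathcal Z_k)$.*

*Proof.* We have $\partial N_\delta\restriction N_k\subseteq\partial N_k$. Also, $Z_\delta^\beta\restriction N_k$ is contained in the set $Z_M$ of $s_k$, where $M$ is $\delta$-suitable of height $\beta$. So $\mathcal Z_\delta$ restricts to $\mathcal Z_k$, and (Z0) follows.

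Let $M$ contain the construction, and let $\beta=\delta_M$. Put $\varepsilon=\delta$ if $\delta$ is countable, and $\varepsilon=\beta$ otherwise. Then $M$ is $\varepsilon$-suitable and $N_\delta\cap M=N_\varepsilon^\beta$. Every member of $\mathcal Z_\delta\cap M$ is covered by finitely many generators in $M$. Inspecting these gives $Z_M\subseteq Z_\varepsilon^\beta\cup\partial N_\delta$, which proves (Z1).

For (Z2), we may replace $Z$ by $Z\restriction N_\varepsilon$, so it suffices to consider the generators of $\mathcal Z_\varepsilon$. Members of $\mathcal Z_k$ for $k<\varepsilon$ are handled by (Z2) for $s_k$. A generator $Z_\varepsilon^{\beta'}$ with $\beta'<\beta$ occurs only when $\delta$ is countable, and then belongs to $M$. If $\beta'\ge\beta$, then $N_\delta\cap M\subseteq N_\varepsilon^{\beta'}$, so $Z_\varepsilon^{\beta'}\cap M\subseteq\partial N_\delta$. Likewise $\partial N_\varepsilon\cap M\subseteq\partial N_\delta$.

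For (Z3), if $\xi\in N_k$ for some $k<\varepsilon$, use the set $B$ provided by $s_k$. Otherwise take $B=N_\delta$. ∎

### The forcing

A condition of $\mathbb A_\delta$ is a tuple $a=(k,q,r,Y,\sigma)$, where:

- $k<\delta$ is its *level*, $q$ is a condition of $Q_k$, $r$ is a variant of $p_k$, and $Y$ is a promise of $s_k$;
- if $\delta=\omega_1$, then $\sigma=\emptyset$, and we omit it;
- if $\delta<\omega_1$, then $\sigma$ is a nonempty finite subset of $\Gamma_\delta$, $q\Vdash\sigma\subseteq C_k$, and the modification defining $r$ is in $N_\delta^{\min\sigma}$. We call $\min\sigma$ the *base*.

We write $q_a,r_a,Y_a=(Z_a,F_a),\sigma_a$ for the components. Put $a'\le a$ if $k'\ge k$, $q'\le q$, $Y'\supseteq Y$, $\sigma'\supseteq\sigma$, the base is unchanged, and
$$q'\Vdash\ r\subseteq r'\ \text{ and }\ (r'\setminus r)\cap[Y]=\emptyset .$$

**Lemma 4.2.** *A condition of level $k$ has an extension of each level $l\in[k,\delta)$ with the same $Y$ and $\sigma$.*

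*Proof.* Put $r'=r\vee(p_l\setminus[Y])$. It is obtained from $p_l$ by deleting $(p_l\setminus r)\cap[Y]$ and substituting the equations of $r\setminus p_l$. Both sets are finite by (O1). This suffices if $\delta=\omega_1$.

If $\delta$ is countable, take a $\delta$-suitable $M$ of height $\min\sigma$. The least witnesses $E,\Gamma$ to (O2) for $s_l\le s_k$ and $q'=q=1$ belong to every $\delta$-suitable model. Hence $E\subseteq M$ and $\sigma\subseteq\Gamma$. So some extension of $q_a$ in $Q_l$ forces that $\sigma\subseteq C_l$ and $\mathrm{hd}((p_l\setminus p_k)\cap[Y])\subseteq M$. By genericity, it also forces $p_k\setminus p_l\subseteq M$. The required modification is therefore in $N_\delta\cap M$. ∎

By this lemma, the second coordinates of an $\mathbb A_\delta$-generic filter generate generic filters on all the $Q_k$. Every condition of $Q_k$ is above some $q_a$; for countable $\delta$, apply (S3) to a suitable model containing it. We thus obtain coherent regular embeddings of the $Q_k$ into the completion of $\mathbb A_\delta$.

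This completion has density at most $\aleph_1$. Let $Q_\delta$ be a dense subalgebra of size at most $\aleph_1$ containing all the $Q_k$, with its new elements renamed as ordinals below $\omega_2$. We regard conditions of $\mathbb A_\delta$ as elements of the completion of $Q_\delta$, so that $a\le q_a$.

Let $p_\delta$ be the union of the $r_a$ for $a$ in the generic filter, and let $\mathcal F_\delta=\bigcup_k\mathcal F_k$. Thus
$$a\Vdash\ r_a\subseteq p_\delta\ \text{ and }\ (p_\delta\setminus r_a)\cap[Y_a]=\emptyset.\tag{4.1}$$

For countable $\delta$, let $C_\delta$ be the union of the sets $\sigma_a$ for $a$ in the generic filter, with the base removed. Let $C_{\omega_1}$ be the set of limit $\beta<\omega_1$ such that the induced $\mathbb A_\beta$-generic filter has base $\beta$, and
$$\mathrm{hd}(p_\beta\setminus p_{\omega_1})\subseteq N_\beta^\beta,\qquad p_{\omega_1}\cap[Z_\beta^\beta]=\emptyset .$$
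This defines $s_\delta$.

**Lemma 4.3.** *Let $a\in\mathbb A_\delta$ have level $k$. Let $\tau$ be a finite set of heights of models, each containing the construction and the level, modification and base (if any) of $a$. If $q_a\Vdash\tau\subseteq C_k$, then some extension of $a$ forces $\tau\subseteq C_\delta$.*

*Proof.* For countable $\delta$, add $\tau$ to $\sigma_a$.

For $\delta=\omega_1$, let $\beta=\min\tau$. Then $b=(k,q_a,r_a,Y_a,\tau)$ belongs to $\mathbb A_\beta$ and forces $\tau\setminus\{\beta\}\subseteq C_\beta$. Applying (3.1) to the conditions below $b$ shows that $b$ forces $p_\beta\cap[Z_\beta^\beta]=\emptyset$. Take $q\le b$ in $Q_\beta$. Then
$$(\beta,\ q,\ p_\beta,\ Y_a\cup(Z_\beta^\beta,\emptyset))$$
extends $a$ and forces $\beta\in C_{\omega_1}$. Repeat with $\tau\setminus\{\beta\}$. ∎

**Lemma 4.4 (Main Lemma).** *Let $M$ contain the construction, and let $\beta=\delta_M$. Every condition forcing $\beta\in C_\delta$ is $(M,\mathbb A_\delta)$-generic.*

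*Proof.* Let $D\in M$ be dense and open. It suffices to show that each such condition is compatible with a member of $D\cap M$.

Suppose first that $\delta$ is countable. Extend the condition to $a\in D$ with $\beta\in\sigma_a$ and $\beta>\min\sigma_a$. The level $k$, the base and the modification of $a$ lie in $M$, and $q_a$ is $(M,Q_k)$-generic. By (G), some $a'\in D\cap M$ has the same level, base and modification, and has $q_{a'}$ compatible with $q_a$. Then
$$(k,\ q_a\wedge q_{a'},\ r_a,\ Y_a\cup Y_{a'},\ \sigma_a\cup\sigma_{a'})$$
extends both.

Now let $\delta=\omega_1$. Extend the given condition to $c=(l,q,r,Y)\in D$ with $l\ge\beta$. The set $p_\beta\setminus r$ is finite, so after a further extension $r$ contains $p_\beta\cap p_{\omega_1}$. By the definition of $C_{\omega_1}$, we may therefore assume that $q$ has these properties:

- it forces that the $\mathbb A_\beta$-generic filter has base $\beta$;
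- it decides the finite set $\mathrm{hd}(p_\beta\setminus r)$, which is a subset of $M$;
- it forces $r\cap[Z_\beta^\beta]=\emptyset$.

The last property implies:

**(4.2)** An equation of $r$ belongs to $M$ if its head is in $M$, or if it is forbidden by a promise of some $s_k$, $k<\beta$, that lies in $M$.

We shall repeatedly reflect $c$ into $M$ and insert the reflections into a condition of $\mathbb A_\beta$, except on a fixed finite set $f$. Only finitely many patterns can occur on $f$, and a repeated pattern will give compatibility.

*Step 1: the choice of $f$.* For each $\xi\in F_c\setminus M$, take $B$ from (Z3). Intersect it with the least ordinal of $M$ above $\xi$, so that $B\cap M\subseteq\xi$. Choose a decreasing sequence of sets $B_n^\xi\in M$ with $\xi\in B_n^\xi\subseteq B$, such that every set in $M$ containing $\xi$ includes one of them.

Then $\langle B_n^\xi\cap M\rangle$ is a direction of $s_\beta$. To see this, let $\gamma\in B\cap M$ and $Z\in\mathcal Z_\beta$, and take $Z^*$ from (Z2). The set $\{\xi'>\gamma:(\xi',\gamma)\notin Z^*\}$ belongs to $M$ and contains $\xi$, so it includes some $B_n^\xi$.

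Apply (O3) for $s_l\le s_\beta$ to $q$ and the union of these directions. We obtain a condition of $Q_\beta$, an integer $n$ and a finite set $w$. Take $a_0\in\mathbb A_\beta$ below that condition. It is compatible with $q$, so its base is $\beta$. Put $B^*=\bigcup_\xi B_n^\xi\in M$.

Choose a finite $f\subseteq N_\beta\cap M$ containing $\mathrm{hd}(p_\beta\setminus r)$ and every bit of $M$ that lies in $F_c\cup F_{a_0}$, is the head of an equation of $w$ in $N_l$, or is modified in $r$. Extend $a_0$ so that $F_{a_0}\cap M=f$ and $q_{a_0}$ decides $r_{a_0}\restriction f=\pi^*$. Then $\pi^*\in M$ by (3.1), and every $a\le a_0$ has $r_a\restriction f=\pi^*$.

*Step 2: the recursion.* We construct $a_0\ge a_1\ge\cdots$ in $\mathbb A_\beta$ with $F_{a_j}\cap M\subseteq f\cup B^*$. Suppose that $a=a_j$ is given, and let $k$ be its level.

By (Z2), choose $Z^*\in\mathcal Z_k\cap M$ containing both $Z_a\cap M$ and $f\times\lambda$. Enlarge $Z_a$ by $Z^*$, and put
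$$Y_j^*=\big(Z^*,\ (F_a\cap M)\setminus f\big)\in M.$$
Then $Y_j^*\subseteq Y_a$. Moreover, these two promises forbid the same equations of $M$ with heads outside $f$.

By Step 1, some condition $q_j\in Q_l$ below both $q$ and $a$ forces $(p_l\setminus p_\beta)\cap[Y_j^*]\subseteq w$. We may assume that it decides $r\restriction f=\pi_j$. By (4.2), $\pi_j\in M$. Since $f\times\lambda\subseteq Z^*$, each equation of $\pi_j$ is constant, or belongs to $w\cup\pi^*$, or comes from the modification defining $r$. Hence **$\pi_j$ ranges over a finite set independent of $j$**.

Furthermore, $q_j$ forces
$$r\restriction f=\pi_j,\qquad \mathrm{hd}(r_a\setminus r)\subseteq f,\qquad \mathrm{hd}\big((r\setminus r_a)\cap[Y_j^*]\big)\subseteq f.\tag{$*_j$}$$
The second assertion holds because $r_a\subseteq p_\beta$. For the third, an equation of $(r\setminus r_a)\cap[Y_j^*]$ lies in $M$ by (4.2), and is not in $p_\beta$ by (4.1). So it belongs to $w$ or comes from the modification, and its head is in $f$.

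Consider the conditions $c'\in D$ of level at least $k$ such that $F_{c'}\subseteq f\cup B^*$ and $q_{c'}$ forces $(*_j)$ with $r_{c'}$ in place of $r$. The set of these conditions belongs to $M$, because the name $r_a$ and all the other parameters do. It contains $(l,q_j,r,Y)$.

Any reduction of $q_j$ to $Q_k$ is below $q_a$, and $q_a$ is $(M,Q_k)$-generic because it forces $\beta\in C_k$. By (G), there is such a condition $c_j\in M$ for which $q_{c_j}$ has a reduction in $Q_k\cap M$ compatible with $q_a$. Let $l'<\beta$ be the level of $c_j$.

Every $\beta$-suitable model contains $s_k$ and $s_{l'}$, and includes $Q_{l'}\cap M$. So it contains the least witnesses $E,\Gamma$ for this reduction. Hence $E\subseteq M$ and $\sigma_a\subseteq\Gamma$. We obtain $q^+\le q_a\wedge q_{c_j}$ in $Q_{l'}$ forcing
$$\sigma_a\subseteq C_{l'}\qquad\text{and}\qquad\mathrm{hd}\big((p_{l'}\setminus p_k)\cap[Y_a]\big)\subseteq M .$$
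Let $r^+$ be $r_{c_j}$ with its equations on $f$ replaced by $\pi^*$. Its modification lies in $M$. Put
$$a_{j+1}=(l',\ q^+,\ r^+,\ Y_a\cup Y_{c_j},\ \sigma_a).$$

We check that $a_{j+1}\le a$. By $(*_j)$ for $c_j$, we have $r_a\subseteq r^+$. Let $e\in r^+\setminus r_a$; its head is outside $f$.

- If the head is in $M$, then $e\in M$ by (3.1). By $(*_j)$ for $c_j$, we have $e\notin[Y_j^*]$, so $e\notin[Y_a]$.
- If the head is outside $M$, then $e\in p_{l'}\setminus p_k$, because both modifications lie in $M$. So $e\notin[Y_a]$ by the choice of $q^+$.

The requirement on $F_{a_{j+1}}$ holds since $F_{c_j}\subseteq f\cup B^*$.

*Step 3: a repeated pattern.* Choose $i<j$ with $\pi_i=\pi_j$. Then $q_j\le a_j\le a_{i+1}\le q_{c_i}$. Work below $q_j$.

On $f$, the systems $r$ and $r_{c_i}$ agree. Off $f$, we have
$$r_{c_i}=r_{a_{i+1}}\subseteq r_{a_j}\subseteq r.$$
Thus $r_{c_i}\subseteq r$.

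Suppose that $e\in r\cap[Y_{c_i}]$ has head outside $f$. By (4.2), $e\in M$. Since $Y_{c_i}\subseteq Y_{a_j}$, we get $e\in[Y_j^*]$, and then $e\in r_{a_j}$ by $(*_j)$. Since $a_j\le a_{i+1}$ and $e\in[Y_{a_{i+1}}]$, we have $e\in r_{a_{i+1}}$. So $e\in r_{c_i}$.

Therefore $(l,q_j,r,Y\cup Y_{c_i})$ extends both $c$ and $c_i\in D\cap M$. ∎

**Proposition 4.5.** *$s_\delta$ is a state, and $s_\delta\le s_k$ for every $k<\delta$.*

*Proof.* Property (O1) follows from (4.1), since any promise of $s_k$ can be added to a condition of level at least $k$. It implies that $p_\delta\cap[Z]$ is countable for $Z\in\mathcal Z_k$, and hence for every generator of $\mathcal Z_\delta$. It is dense to add to $F_a$ another free bit from any given block of $N_\delta$. This proves (S2).

Lemmas 4.3 and 4.4, together with (S3) for the $s_k$, give (S3). Thus $\omega_1$ is preserved, and (S4) follows.

Given a condition $q'\in Q_\delta$, choose $a\le q'$ of some level $l\ge k$.

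For (O3), apply (O3) for $s_l\le s_k$ to $q_a$, and add to $w$ the equations in the modification of $a$. Given a promise $Y$, first perform the lift in $Q_l$ and then add $Y$ to $Y_a$. By (4.1), this gives the required lift in $Q_\delta$.

For (O2), likewise take witnesses for $q_a$. Add the modified bits to $E$, and shrink $\Gamma$ to a club of heights of models containing the construction and $a$. Given $Y$ and $\sigma$, perform the lift in $Q_l$, decide $\tau=\sigma\cap C_l$, add $Y$ to $Y_a$, and apply Lemma 4.3.

It remains to show that $1$ is a reduction of $1$. Let $E=\emptyset$, and let $\Gamma$ be a club of heights of models containing the construction and $k$. Given $q\in Q_k$, $Y$ and $\sigma$, strengthen $q$ to decide $\tau=\sigma\cap C_k$.

If $\delta=\omega_1$, apply Lemma 4.3 to $(k,q,p_k,Y)$. If $\delta$ is countable, then $C_k\cap\Gamma_\delta$ is forced to be nonempty by (S3). Strengthen $q$ to decide its minimum $\beta$. By genericity, $\beta$ belongs to each of the models whose heights are in $\tau$. Apply Lemma 4.3 to $(k,q,p_k,Y,\{\beta\})$. ∎

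## 5. Deciding a real on an infinite set

Call a function on $2^\lambda$ *finitary over $N$* if it depends on finitely many bits, all in $N$.

**Proposition 5.1.** *Let $s$ be a state, $q$ a condition of $Q$, and $r$ a variant of $p$. Let $\langle h_n:n<\omega\rangle$ name a sequence of $2$-valued functions finitary over $N$. There are $s'\le s$ and $q'\le q$ forcing, in $Q'$, that $r\subseteq p'$ and that, for some $i<2$, infinitely many $h_n$ are constantly $i$ on $K(p')$.*

*Proof.* Take a model $M$ containing the data, and take $q'\le q$ in $Q$ forcing $\delta_M\in C$. Work in a $Q$-extension containing $q'$, and put $X=(N\cap M)\setminus\mathrm{hd}(r)$.

By genericity and (3.1), each $h_n\restriction K(r)$ is a function of finitely many bits of $X$. So we may regard $h_n$ as a function on the set $\Omega$ of Section 2. Let $\chi_0$ be the pointwise limit of a subsequence of the $h_n$. Take $\chi$ from Lemma 2.1, and let $i$ be its value at the zero function.

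A *ladder* is a set $L\subseteq X$ such that, for every $\gamma\in L$ and $Z\in\mathcal Z\cap M$, all but finitely many $\xi\in L$ satisfy $\gamma<\xi$ and $(\xi,\gamma)\notin Z$. Subsets of ladders are ladders. By (Z0), $X\cap b$ is a ladder for every block $b$.

A *precondition* is a triple $(v,F,Z)$ such that:

- $F\subseteq X$ is finite and $Z\in\mathcal Z\cap M$;
- $v$ is a finite system with heads in $X\setminus F$ and arguments in $F$;
- there is a finite family $\Lambda$ of disjoint ladders covering $F$, such that each nonconstant equation of $v$ has its head and arguments in a single member of $\Lambda$.

Its *points* are the functions $y_t\in\Omega$, for $t\in2^F$, that extend $t$, satisfy $v$, and vanish outside $F\cup\mathrm{hd}(v)$. Let $\mathbb P$ consist of the preconditions all of whose points have $\chi$-color $i$. An extension $(v',F',Z')$ must enlarge all three coordinates and satisfy $(v'\setminus v)\cap[Z]=\emptyset$. The poset $\mathbb P$ is countable and contains $(\emptyset,\emptyset,\emptyset)$.

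*Perturbing a precondition.* Fix a witness $\Lambda$, and let $\mathcal P=\Lambda\cup\{X\setminus\bigcup\Lambda\}$. Choose a finite $S\supseteq F\cup\mathrm{hd}(v)$ such that $\gamma<\xi$ and $(\xi,\gamma)\notin Z$ whenever $L\in\Lambda$, $\gamma\in F\cap L$ and $\xi\in L\setminus S$.

Let $\varphi\in\Phi(\mathcal P,S)$, and let $S'$ be any finite subset of $X$ containing $S$ and the supports of all the $\varphi(y_t)$. For each $\xi\in S'\setminus(F\cup\mathrm{hd}(v))$, add the equation
$$x(\xi)=\varphi(y_{x\restriction F})(\xi).$$
For $L\in\Lambda$, the function $y_t\restriction L$ depends only on $t\restriction L$. Outside $\bigcup\Lambda$, it does not depend on $t$. So this equation can be written with arguments $F\cap L$ if $\xi\in L\setminus S$, and as a constant equation otherwise. The result is a precondition with points $\varphi(y_t)$, and none of its new equations is in $[Z]$.

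*Claim 1. For every $m$, it is dense that some $h_n$ with $n>m$ is constantly $i$ on $K(r\cup v)$.*

Apply Lemma 2.1 to the points of a condition. All the $\varphi(y_t)$ have color $i$ under both $\chi$ and $\chi_0$. Choose $n>m$ with $h_n(\varphi(y_t))=i$ for all $t$. Perturb using a set $S'$ that contains the bits on which $h_n$ depends. This proves the claim.

Say that $(v,F,Z)\in\mathbb P$ *accepts* a set $B$ if, for every finite $F'\subseteq(B\cap X)\setminus\mathrm{hd}(v)$ and every $Z'\in\mathcal Z\cap M$, it has an extension $(v',F\cup F',Z\cup Z')$ with $(v'\setminus v)\cap[Z']=\emptyset$.

*Claim 2. It is dense to accept a given finite union of ladders.*

Add disjoint ladders to $\Lambda$ so that it covers the union. By Lemma 2.1, perturb the condition so that its points have color $i$ and form a $(\chi,\mathcal P)$-stable set. Include in $S'$ a set $S_0$ witnessing stability. Call the result $(v,F,Z)$.

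For $F'$ and $Z'$ as above, $(v,F\cup F',Z\cup Z')$ is a precondition with the same witness $\Lambda$. Each of its points agrees on $S_0$ with a point of $(v,F,Z)$. By stability it has a perturbation all of whose points have color $i$. This is the required extension.

*Claim 3. For every fan $\langle B_n\rangle$ of $s$, it is dense to accept some $B_n$.*

Otherwise, enumerate as $\langle t_n:n<\omega\rangle$ the conditions below a counterexample. Choose a finite $F_n\subseteq B_n\cap X$ that $t_n$ does not accept. If $\langle B_n^j\rangle_n$ is one of the directions forming the fan, then $\bigcup_n(F_n\cap B_n^j)$ is a ladder. By Claim 2, some $t_n$ accepts $\bigcup_mF_m$, a contradiction.

Return to $V$. Let $Q'$ be an algebra as in (S1) for $Q*\dot{\mathbb P}$, where $\dot{\mathbb P}$ is trivial off $q'$. Below $q'$, let $p'$ be the union of $r$ and the systems $v$ in the generic filter. Off $q'$, let $p'=p$. Keep the frame, $C$ and $\mathcal F$.

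All new equations lie in $M$. By (Z2), whether they avoid $[Z]$ is controlled by some $Z^*\in\mathcal Z\cap M$, and it is dense to add $Z^*$ to a condition. This gives (O1). Claim 2 shows that every block keeps infinitely many free bits, so (S2) holds. Property (S3) persists because the second forcing is countable.

Property (O2) holds with $E=N\cap M$. For (O3), use Claim 3 and strengthen the $Q$-coordinate to decide a condition $(v,F,Z)$ and an $n$ such that this condition accepts $B_n$. Let $w$ consist of $v$ and the equations of the modification defining $r$. Acceptance and (Z2) provide the required lifts.

Finally, Claim 1 gives the conclusion. ∎

## 6. Proof of Theorem A

Let $\mathbb T$ consist of the triples $t=(s,q,r)$, where $s$ is a state, $q$ is a condition of $Q_s$, and $r$ is a variant of $p_s$. Put
$$(s',q',r')\le(s,q,r)\iff s'\le s,\quad q'\le q,\quad q'\Vdash K(r')\subseteq K(r).$$
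If $s'\le s$, then $(s,q,r)$ has an extension with state $s'$, obtained from $r\vee p_{s'}$.

Let $G$ be $\mathbb T$-generic. The states occurring in $G$ generate a generic filter $\mathcal G$ on the preorder of states. For $s\in\mathcal G$, the second coordinates induce a $V$-generic filter $H_s\subseteq Q_s$. Put $V_s=V[H_s]$.

Since $\mathcal G$ is directed, $H_s$ depends only on the algebra $Q_s$. There are $\aleph_2$ possible algebras, each of size at most $\aleph_1$. Hence:

**(6.1)** At most $\aleph_2^V$ subsets of $\omega_1$ belong to $\bigcup_{s\in\mathcal G}V_s$.

Any bit can be added to $N_s$, and then decided by finitely many constant equations. So $G$ determines a point $x\in2^\lambda$ that belongs to $K(r)$ for every $(s,q,r)\in G$.

**Lemma 6.1.** *For every $g:\omega_1\to V$ in $V[G]$, there are $s\in\mathcal G$ and a sequence $\langle h_\alpha:\alpha<\omega_1\rangle\in V_s$ of functions finitary over $N_s$ such that $g(\alpha)=h_\alpha(x)$ for all $\alpha$.*

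*Proof.* Let $t_0=(s_0,q_0,r_0)$ force that $\dot g$ is such a function. Each state occurs in at most $\aleph_1$ conditions of $\mathbb T$. By bookkeeping, build a continuous sequence $\langle s_k:k<\omega_1\rangle$ such that, for every $\alpha$, every condition whose state is on the sequence has an extension deciding $\dot g(\alpha)$ whose state occurs later on the sequence.

Let $s^*$ be its limit. Choose $q^*\in Q_{s^*}$ below $(0,q_0,r_0,(\emptyset,\emptyset))$. Then $t^*=(s^*,q^*,p_{s^*})$ extends $t_0$.

Fix $\alpha$ and a condition $(k,q,r,(Z,F))\in\mathbb A_{\omega_1}$. Strengthen $q$ to decide $F_0=F\setminus\mathrm{hd}(r)$. For each $\tau\in2^{F_0}$ in turn, extend the current condition as follows, keeping the same promise.

Take $t_\tau=(s_l,q',r')\le(s_k,q,r\cup\tau)$ deciding $\dot g(\alpha)$. The system $(r\cup\tau)\vee r'$ has the same solutions as $r'$. By (O1), only finitely many of its equations outside $r$ lie in $[Z]$. Add finitely many constant equations at free bits so as to fix the values of their heads. Then replace those equations by constant ones. We obtain $r''\supseteq r\cup\tau$ with
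$$K(r'')\subseteq K(r')\qquad\text{and}\qquad(r''\setminus r)\cap[Z]=\emptyset.$$
After strengthening $q'$, the tuple $(l,q',r''\setminus\tau,(Z,F))$ extends the current condition.

After all these steps, the resulting condition is below the second coordinate of each $t_\tau$. It also forces that every solution of $p_{s^*}$ extending $\tau$ solves the system of $t_\tau$. Such conditions are dense in $\mathbb A_{\omega_1}$.

Suppose that $t^*\in G$. In $V_{s^*}$, choose one such condition in the generic filter for each $\alpha$. Let $h_\alpha(y)$ be the value decided by $t_{y\restriction F_0}$. For $\tau=x\restriction F_0$, some member of $G$ extends $t_\tau$. Hence $g(\alpha)=h_\alpha(x)$. ∎

**Cardinals.** By Lemma 6.1, every function $\omega_1\to V$ in $V[G]$ takes its values in a sequence of finite sets belonging to some $V_s$. Each $V_s$ preserves $\omega_1$ and $\omega_2$, so $V[G]$ does too.

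Next, $\mathbb T$ has the $\aleph_3$-chain condition. Given $\aleph_3$ conditions, GCH lets us thin out so that the sets $N$ form a $\Delta$-system whose root is an initial segment of each. Each $\mathcal Z$ is determined by at most $\aleph_1$ subsets of $N\times N$, since $\partial N\in\mathcal Z$. So there are only $\aleph_2$ types of conditions under order isomorphisms of the sets $N$, with $Q,q,\dot C,\dot{\mathcal F}$ held fixed. Two conditions of the same type are compatible by Lemma 3.2, using the union of their variants. Thus all cardinals are preserved.

Since $|\mathbb T|=\aleph_3$, counting names gives $2^{\aleph_1}\le\aleph_3$. For blocks $b<b'$, the reals $x\restriction b$ and $x\restriction b'$ differ by density: choose a free bit of $b'$, decide the corresponding bit of $b$, and give the first bit the opposite value. Hence $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$.

Lemma 6.1 and (6.1) now prove clause (2) of Theorem A.

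**Lemma 6.2.** *Every $g:\omega_1\to V$ in $V[G]$ has an uncountable restriction that belongs to some $V_s$, $s\in\mathcal G$.*

*Proof.* Let $(s,q,r)$ force $g(\alpha)=h_\alpha(x)$ for all $\alpha$, where $\langle h_\alpha\rangle$ is a $Q_s$-name as in Lemma 6.1. In the $Q_s$-extension, choose finite assignments $\tau_\alpha$ to free bits of $r$ in $N_s$ such that $h_\alpha$ is constant on $K(r\cup\tau_\alpha)$. Pass to a $\Delta$-system, decide its root assignment, and add that assignment to $r$. We may then assume that the $\tau_\alpha$, for $\alpha$ in an uncountable set $\Sigma$, have disjoint domains.

Take any continuous sequence of length $\omega_1$ starting with $s$, and let $s^*$ be its limit. We claim that $(0,q,r,(\emptyset,\emptyset))$ forces $\tau_\alpha\subseteq p_{s^*}$ for unboundedly many $\alpha\in\Sigma$.

Let $(k,q',r',(Z,F))$ be an extension. Take a reduction of $q'$ to $Q_s$, with its countable set $E$. Strengthen this reduction to decide an arbitrarily large $\alpha\in\Sigma$ and the assignment $\tau_\alpha$, in such a way that its domain avoids $E$, $F$, and the bits modified in $r$ and $r'$. Lift with the promise $(\emptyset,\mathrm{dom}\,\tau_\alpha)$. All bits of $\mathrm{dom}\,\tau_\alpha$ are then free in $r'$, so $\tau_\alpha$ can be added to $r'$. This proves the claim.

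Below the corresponding condition of $\mathbb T$, the restriction of $g$ to $\{\alpha\in\Sigma:\tau_\alpha\subseteq p_{s^*}\}$ belongs to $V_{s^*}$. ∎

Apply Lemma 6.2 to the increasing enumeration of an uncountable subset of $\omega_1$. Together with (6.1), this proves clause (3).

**The ultrafilter.** By (O1), (S4) and (6.1), the family $\bigcup_{s\in\mathcal G}\mathcal F_s$ is a base, of size at most $\aleph_2$, for a uniform filter $U$ on $\omega_1$. We show that $U$ is an ultrafilter.

Let $\dot A$ name a subset of $\omega_1$. By Lemma 6.1, it suffices to work below a condition $t_0$, with state $s_0$, that forces
$$A=\{\alpha:h_\alpha(x)=1\},$$
where $\langle h_\alpha\rangle$ is a $Q_{s_0}$-name for $2$-valued functions finitary over $N_{s_0}$.

Take any generic $G\ni t_0$. In $V_{s_0}$, enumerate $\mathcal F_{s_0}$ as $\langle A_\zeta:\zeta<\omega_1\rangle$. For each $\eta<\omega_1$, choose there a sequence $\langle\alpha_{\eta,n}:n<\omega\rangle$ that lies eventually in each $A_\zeta$ with $\zeta\le\eta$.

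By Proposition 5.1 and density, for each $\eta$ there are $s(\eta)\in\mathcal G$, an infinite $z_\eta\subseteq\omega$ in $V_{s(\eta)}$, and $i_\eta<2$ such that
$$h_{\alpha_{\eta,n}}(x)=i_\eta\qquad(n\in z_\eta).$$
Choose $Q_{s(\eta)}$-names $\dot z_\eta$ for these sets. Apply Lemma 6.2 to the function $\eta\mapsto(s(\eta),\dot z_\eta,i_\eta)$. Its restriction to some uncountable $\Sigma$ belongs to some $V_s$, and we may assume that $i_\eta=i$ on $\Sigma$.

Since $|Q_s|\le\aleph_1$, the states $s(\eta)$ for $\eta\in\Sigma$ lie in a ground-model set of size $\aleph_1$. By Proposition 4.5, densely many states extend or are incompatible with each member of that set. So some $s^*\in\mathcal G$ extends $s_0$, $s$, and all these $s(\eta)$. Consequently
$$B=\{\alpha_{\eta,n}:\eta\in\Sigma,\ n\in z_\eta\}$$
belongs to $V_{s^*}$. It meets every member of $\mathcal F_{s_0}$, because $\Sigma$ is unbounded. Also $h_\alpha(x)=i$ for all $\alpha\in B$.

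It follows that in $V$ there are $t_1=(s_1,q_1,r_1)\le t_0$, a $Q_{s_1}$-name $\dot B$, and $i<2$ such that $t_1$ forces these last two statements. Then $q_1$ forces in $Q_{s_1}$ that $B$ meets every member of $\mathcal F_{s_0}$. It also forces that $h_\alpha$ is constantly $i$ on $K(r_1)$ for each $\alpha\in B$. Otherwise, strengthening $q_1$ and adding finitely many constant equations would contradict the choice of $t_1$.

Define $s_2$ from $s_1$ by changing only its last coordinate. Below $q_1$, let that coordinate be
$$\mathcal F_{s_0}\cup\{B\cap A':A'\in\mathcal F_{s_0}\},$$
and off $q_1$, let it be $\mathcal F_{s_0}$. These sets are uncountable because $\mathcal F_{s_0}$ contains all tails. So $s_2$ is a state. Moreover $s_2\le s_0$, since the last coordinate enters the order only through the inclusion in (O1).

The condition $(s_2,q_1,r_1)$ extends $t_0$. It forces that $B\in U$, and that $B$ is contained in or disjoint from $A$. Thus $U$ is an ultrafilter, and Theorem A is proved. ∎

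## 7. Proof of Theorem B

We use Moore's theorem [Mo]: there is $o:\omega_1\times\omega_1\to2$ such that for all uncountable $X,B\subseteq\omega_1$ and each $i<2$, there are $\gamma\in X$ and $\alpha\in B$ with $\gamma<\alpha$ and $o(\gamma,\alpha)=i$.

Let $U$ be a uniform ultrafilter on $\omega_1$ with a base of size $\mu=\mathfrak u(\omega_1)\ge\aleph_2$. Suppose that a tree $T$ as in the theorem has at least $\mu^+$ cofinal branches.

We first show that $U$ is regular, by an argument of Benda and Ketonen [BK]. Identifying $T$ with $\omega_1$, the maps $\alpha\mapsto b\restriction\alpha$ give $\aleph_3$ eventually different functions $\omega_1\to\omega_1$. They are linearly ordered modulo $U$, so one of them, $g$, has at least $\aleph_2$ predecessors. Compose these predecessors with injections $g(\alpha)\to\omega$. We get $\aleph_2$ eventually different functions into $\omega$, each defined on a set in $U$. One of them, $f$, has distinct predecessors $f_\eta$ for $\eta<\omega_1$. The sets
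$$\{\alpha:f_\eta(\alpha)<f(\alpha),\text{ and no }\zeta<\eta\text{ has }f_\zeta(\alpha)=f_\eta(\alpha)\}$$
belong to $U$, and each $\alpha$ lies in only finitely many of them. Reindexing by $T$, we obtain finite sets $a_\alpha\subseteq T$ such that $\{\alpha:t\in a_\alpha\}\in U$ for every $t\in T$.

For a branch $b$, let $\Delta_b(\alpha)$ be the least $\gamma$ such that $b\restriction(\gamma+1)$ is not an initial segment of any member of $a_\alpha$. By the pigeonhole principle, there are a set $\mathcal C$ of $\mu^+$ branches, a set $B\in U$ and $i<2$ with
$$o(\Delta_b(\alpha),\alpha)=i\qquad(b\in\mathcal C,\ \alpha\in B).$$

Since $|T|=\aleph_1$, some $b\in\mathcal C$ shares each of its proper initial segments with another member of $\mathcal C$. So there are an uncountable $X\subseteq\omega_1$ and branches $b_\gamma\in\mathcal C$, for $\gamma\in X$, such that $b_\gamma$ first differs from $b$ at $\gamma$.

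For each $\delta<\omega_1$, choose $\alpha_\delta\in B$ above $\delta$ with $b\restriction\delta\in a_{\alpha_\delta}$. The nodes $b_\gamma\restriction(\gamma+1)$ are pairwise incomparable. Therefore $\Delta_{b_\gamma}(\alpha_\delta)=\gamma$ for all but finitely many $\gamma\in X\cap\delta$. It follows that
$$\{\gamma\in X\cap\delta:o(\gamma,\alpha_\delta)\ne i\}$$
is finite. By Fodor's lemma, it equals a fixed set $e$ for stationarily many $\delta$.

Choose increasing $\omega_1$-sequences of such ordinals $\delta_\eta$ and of ordinals $\gamma_\eta\in X\setminus e$, with $\gamma_\eta<\delta_\eta<\alpha_{\delta_\eta}<\gamma_{\eta+1}$. Then $o(\gamma_\eta,\alpha_{\delta_\zeta})=i$ whenever $\gamma_\eta<\alpha_{\delta_\zeta}$. This contradicts Moore's theorem and proves the first assertion.

If $2^{\aleph_0}\le\aleph_2$, write $2^{<\omega_1}$ as the union of a nondecreasing $\omega_2$-sequence of downward closed subtrees of size $\aleph_1$. Every cofinal branch lies in one of them. Hence $2^{\aleph_1}\le\aleph_2\cdot\mathfrak u(\omega_1)=\mathfrak u(\omega_1)$. ∎
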